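\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title[Sums of dilated functions and sum-free sets]{Negative values of sums of dilated functions\\ and large sum-free subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for large $N$, every set of $N$ non-zero integers has a sum-free subset of size at least $N/3+\exp((\log N)^{1/1000})$. This improves Bedert's bound $N/3+c\log\log N$. The result follows from a one-sided estimate for sums of dilated functions, whose proof uses the spectral norms of GCD matrices. The same estimate shows that Erd\H os--Szekeres products with distinct exponents have superpolynomial maximum modulus.
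\end{abstract}

\maketitle

\section{Introduction}

A theorem of Erd\H os~\cite{erdos} asserts that among any $N$ distinct non-zero integers $n_1,\dots,n_N$ one can find $N/3$ which form a \emph{sum-free} set, that is, a set containing no solution of $x+y=z$. Indeed, for every real $x$ those $n_k$ for which the fractional part $\{n_kx\}$ lies in $(1/3,2/3)$ form such a set. For almost all $x$ their number is
\begin{equation}\label{count}
\frac N3-\frac{\sqrt3}{\pi}\sum_{k=1}^Nf(n_kx),\qquad\text{where}\quad f(x)=\sum_{j=1}^\infty\frac{\chi(j)}{j}\cos2\pi jx
\end{equation}
and $\chi$ is the non-principal character modulo $3$. The sum over $k$ has mean zero.

Let $s(N)$ be the largest integer such that every set of $N$ non-zero integers has a sum-free subset of size $s(N)$. How fast does $s(N)-N/3$ grow? Alon and Kleitman~\cite{ak} proved that $s(N)\ge(N+1)/3$, and Bourgain~\cite{bo97} obtained $(N+2)/3$ for sets of $N\ge3$ positive integers. Eberhard, Green and Manners~\cite{egm} showed that $s(N)=N/3+o(N)$. In 2025 Bedert~\cite{bed} proved that the excess is unbounded, in the form
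\begin{equation}\label{bedert}
s(N)\ge N/3+c\log\log N .
\end{equation}
This is the strongest lower bound known to us.

We will show that the excess is larger than every power of $\log N$. Our starting point is the work of Aistleitner, Berkes, Seip and Weber~\cite{absw}, who control the $L^2$ norm of a sum of dilated functions by the spectral norm of a greatest common divisor (GCD) matrix. They apply this to convergence problems. Here it serves to bound the Fourier coefficients of a positive majorant of $|\sum_k\cos2\pi n_kx|$.

The theorems are stated in Section~\ref{results}. Section~\ref{role} describes the method and its origins. The lemmas are collected in Section~\ref{aux}, and the theorems are deduced from them in Section~\ref{proofs}.

\section{Results}\label{results}

The letter $C$ and the symbols $\ll$, $\gg$ refer to absolute positive constants. In all statements, $N$ is assumed to exceed a suitable absolute constant.

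\begin{theorem}\label{th1}
Every set of $N$ non-zero integers contains a sum-free subset of size at least
$$
\frac N3+\exp\left((\log N)^{1/1000}\right).
$$
\end{theorem}

\begin{theorem}\label{th2}
For all distinct positive integers $n_1,\dots,n_N$ we have
$$
\max_{|z|=1}\ \prod_{k=1}^N|1-z^{n_k}|\ \ge\ \exp\exp\left((\log N)^{1/1000}\right).
$$
\end{theorem}

Erd\H os and Szekeres~\cite{es} introduced these products with repeated exponents allowed, and proved the lower bound $\sqrt{2N}$. In that setting the maximum can be as small as $\exp(C(\log N)^4)$, by a theorem of Belov and Konyagin~\cite{bk}. The case of distinct exponents was studied by Bourgain and Chang~\cite{bc}, and we know of no earlier superpolynomial lower bound for it. Theorem~\ref{th2} shows that the two problems have different answers.

Both theorems come from the following one.

\begin{theorem}\label{th3}
Let $b$ be a completely multiplicative function with values in $[-1,1]$ and $b(1)=1$, and let $f\in L^2(0,1)$ be the periodic function
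$$
f(x)=\sum_{j=1}^\infty\frac{b(j)}{j}\cos2\pi jx .
$$
If $n_1,\dots,n_N$ are distinct non-zero integers, then
$$
\sum_{k=1}^Nf(n_kx)<-2\exp\left((\log N)^{1/1000}\right)
$$
on a set of positive measure.
\end{theorem}

The estimate~\eqref{bedert} was obtained from a lower bound for the $L^1$ norm of the sum in~\eqref{count}. No such bound can give Theorem~\ref{th1}, since for $n_k=k$ this norm is $\ll(\log N)^2$. It is therefore essential to use the sign of the sum.

For $f(x)=\cos2\pi x$, Theorem~\ref{th3} concerns Chowla's cosine problem and contains nothing new. Bounds of this shape are due to Bourgain~\cite{bo86} and Ruzsa~\cite{ruzsa}, and powers of $N$ were reached by Jin, Milojevi\'c, Tomon and Zhang~\cite{jmtz} and by Bedert~\cite{bed2}. Those proofs exploit the fact that the Fourier coefficients take only two values, which fails for the sum in~\eqref{count}.

We have not optimized the exponent $1/1000$. We do not determine the true order of $s(N)-N/3$. In particular, we leave open whether it exceeds a fixed power of $N$.

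\section{The role of GCD matrices and positive majorants}\label{role}

Fix $\alpha\in(1/2,1)$ and put $f_\alpha(x)=\sum_{j\ge1}j^{-\alpha}\sin2\pi jx$. For at most $N$ distinct positive integers $m_k$ and real numbers $c_k$ one has
\begin{equation}\label{gcd}
\begin{split}
\int_0^1\Big(\sum_kc_kf_\alpha(m_kx)\Big)^2dx&=\frac{\zeta(2\alpha)}2\sum_{k,\ell}c_kc_\ell\frac{(\gcd(m_k,m_\ell))^{2\alpha}}{(m_km_\ell)^\alpha}\\
&\le\exp\left(C_\alpha(\log N)^{1-\alpha}\right)\sum_kc_k^2 ,
\end{split}
\end{equation}
where $C_\alpha$ depends only on $\alpha$. This is a weak form of~\cite[Lemmas 1 and 2]{absw}, which rest on the eigenvalue bounds of Aistleitner, Berkes and Seip~\cite{abs}. What matters here is that the bound does not depend on the size of the $m_k$, and that the exponent $1-\alpha$ can be made small.

We write $e(x)=e^{2\pi ix}$ and $\hat h(m)=\int_0^1h(x)e(-mx)\,dx$. The norm of $\ell^p(\Z)$ is denoted by $\|\cdot\|_p$. Given $n_1,\dots,n_N$, let
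$$
a(m)=\#\{k:n_k=m\}+\#\{k:n_k=-m\}.
$$
Thus $a$ is even, takes values in $\{0,1,2\}$, has sum $2N$, and vanishes at $0$ and at non-integers. Put
$$
P(x)=\sum_{m\in\Z}a(m)e(mx),\qquad g=|P|,\qquad u=\hat g .
$$
These three functions are real and even. With $d$ the divisor function, let
$$
v(m)=\sum_{j\ge1}\frac{d(j)}j\,a(m/j),\qquad v_Y(m)=\sum_{j>Y}\frac{d(j)}j\,a(m/j).
$$
Finally, let $T$ be the largest multiple of $4$ with $T^{400}\le\log N$, and put
$$
K=\exp\left((\log N)^{1/1000}\right),\qquad\text{so that}\qquad\log K\le2T^{2/5}.
$$

Suppose that Theorem~\ref{th3} fails. M\"obius inversion, as in Bourgain's work~\cite{bo97}, expresses $P$ through dilates of $\sum_kf(n_kx)$. Since this sum is bounded below, we obtain a majorant of $g$ whose non-constant Fourier coefficients are, up to a negligible error, bounded by $v$. We estimate $\|v\|_2$ by~\eqref{gcd}. We estimate $\|v\|_\infty$ through the size of dissociated sets, which also plays a central part in~\cite{bed}. The outcome is
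\begin{equation}\label{H}
\int_0^1g(x)\,dx\le K^2,\qquad\quad\|u\|_p\le TN^{1/p}\quad(2\le p\le T^{200}).
\end{equation}

The main task is to derive a contradiction from~\eqref{H} and this majorant. We first find a large set on whose differences $a$ is dense. We then pass to two measures with respect to which every translate of $a$ is nearly constant. This produces a non-zero periodic function of finite support, which is absurd.

Several ideas come from earlier work. The plan of finding a dense piece and then making it homogeneous follows~\cite{jmtz}, although the arguments for both steps are different. The first step is motivated by the additively non-smoothing sets of Bateman and Katz~\cite{bak}. Lemma~\ref{welch} is a variant of Welch's bound~\cite{welch}. Lemma~\ref{period} uses the sampling method of Croot and Sisask~\cite{cs}, and its concluding argument is modelled on Green and Konyagin~\cite{gk} and Green and Sanders~\cite{gs}.

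\section{Auxiliary results}\label{aux}

\begin{lemma}\label{tail}
If $\log Y\ge T^{1/3}$, then $\|v_Y\|_2\le Y^{-1/4000}\sqrt N$. Moreover, $\|v\|_2\ll T^{2/3}\sqrt N$.
\end{lemma}

\begin{proof}
Take $\alpha=1-1/2000$. For $j>Y$ we have $d(j)/j\ll Y^{-1/3000}j^{-\alpha}$. By Parseval's identity and~\eqref{gcd},
$$
\sum_{m\in\Z}\Big(\sum_{j\ge1}\frac{a(m/j)}{j^\alpha}\Big)^2=4\int_0^1\Big(\sum_{\ell\ge1}a(\ell)f_\alpha(\ell x)\Big)^2dx\ll N\exp(CT^{1/5}).
$$
This gives the first claim. The second follows on taking $\log Y=T^{1/3}$, because
$$
\|v-v_Y\|_2\le\|a\|_2\sum_{j\le Y}\frac{d(j)}j\le2\sqrt N\,(1+\log Y)^2 .\qedhere
$$
\end{proof}

\begin{lemma}\label{sup}
If $\int_0^1g\le K^2$, then $\|v\|_\infty\ll T^{4/5}$.
\end{lemma}

\begin{proof}
Let $\ell_1,\dots,\ell_r$ lie in the support of $a$ and be \emph{dissociated}, meaning that no non-trivial combination of them with coefficients in $\{-1,0,1\}$ vanishes. Put $Z(x)=\sum_i\cos2\pi\ell_ix$. For real $s$,
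$$
\int_0^1e^{sZ}dx\le\int_0^1\prod_i(\cosh s+\sinh s\cos2\pi\ell_ix)\,dx=(\cosh s)^r\le e^{rs^2/2}.
$$
Hence $|Z|\le\sqrt{6r\log N}$ outside a set of measure at most $2N^{-3}$. As $g\le2N$, we get
$$
r\le\int_0^1PZ\,dx\le K^2\sqrt{6r\log N}+4rN^{-2},
$$
and so $r\le24K^4\log N$.

Now fix $m\neq0$. Since $d(j)\le2\sqrt j$, the terms with $j>N^2$ contribute at most $4$ to $v(m)$. Let $\mathcal J$ be the set of $j\le N^2$ with $a(m/j)>0$. Choose a maximal sequence $j_1,\dots,j_r$ in $\mathcal J$ in which each term has a prime factor dividing no earlier term. The integers $m/j_i$ are dissociated, since in a signed sum of the $1/j_i$ the last term is the only one whose denominator contains its new prime.

By maximality, every prime factor of an element of $\mathcal J$ divides $j_1\cdots j_r\le N^{2r}$. There are thus at most $72K^4(\log N)^2$ such primes $p$. Mertens' estimate gives
$$
v(m)\le4+2\prod_p(1-1/p)^{-2}\ll(\log K)^2\ll T^{4/5}.\qedhere
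$$
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{dense}
Assume~\eqref{H}. Then there is a finite set $X_0\subset\Z$ such that
$$
|X_0|\ge Ne^{-T^6}\qquad\text{and}\qquad\frac1{|X_0|^2}\sum_{\ell,\ell'\in X_0}u(\ell-\ell')\ge T^{-25}.
$$
\end{lemma}

\begin{proof}
All integrals are taken over tori, with normalized Haar measure.

\emph{Step 1.} We have
$$
\iint P(x)P(y)P(x+y)\,dx\,dy=\sum_ma(m)^3\ge2N .
$$
Let $\omega(x,y)$ be $1$, $1/2$ or $0$ according as $g(x+y)$ is greater than, equal to, or less than $g(y)$. The substitution $y\mapsto-x-y$ preserves the integrand and turns $\omega$ into $1-\omega$. Inserting the factor $\omega$ therefore halves the integral.

Put $G=g*g$, so that $\int G^2=\|u\|_4^4\le T^4N$. The points $y$ with $G(y)>2T^4g(y)$ contribute, in absolute value, at most
$$
\int_{\{G>2T^4g\}}g(y)G(y)\,dy\le\frac1{2T^4}\int G^2\le\frac N2 .
$$
Define $\kappa(x,y)=\omega(x,y)$ if $g(y)>0$ and $G(y)\le2T^4g(y)$, and $\kappa(x,y)=0$ otherwise. Let $H_y=\{x:\kappa(x,y)>0\}$. If $H_y$ is non-empty, then
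\begin{equation}\label{mass}
\int_{H_y}g(x)\,dx\le\int g(x)\frac{g(x+y)}{g(y)}\,dx=\frac{G(y)}{g(y)}\le2T^4 .
\end{equation}
Since $\kappa(-x,-y)=\kappa(x,y)$, the function
$$
\gamma(m)=\iint\kappa(x,y)P(x)P(y)e(m(x+y))\,dx\,dy
$$
is real, and we have shown that $\sum_ma(m)\gamma(m)\ge N/2$. Put $t=T^5$. Jensen's inequality with the weights $a(m)/(2N)$, together with $a\le2$, yields
\begin{equation}\label{gam}
\sum_m\gamma(m)^t\ge4^{-t}N .
\end{equation}

\emph{Step 2.} On the subtorus $x_1+\dots+x_t+y_1+\dots+y_t=0$, let $\mathfrak m$ be the measure with density $\prod_ig(x_i)g(y_i)$. Its total mass is $\|u\|_{2t}^{2t}\le T^{2t}N$. The left-hand side of~\eqref{gam} is the integral of $\prod_i\kappa(x_i,y_i)P(x_i)P(y_i)$ over this subtorus. Take absolute values and average over the permutations of $y_1,\dots,y_t$. We obtain
$$
4^{-t}N\le\int\Pi\,d\mathfrak m,
$$
where $\Pi$ is the proportion of permutations $\pi$ with $x_i\in H_{y_{\pi(i)}}$ for all $i$. Writing $d_i=\#\{j:x_i\in H_{y_j}\}$, we have
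$$
\Pi\le\frac1{t!}\prod_id_i\le e^t\prod_i\frac{d_i}t .
$$

Let $J=576T^4$. At points where $d_i\le t/J$ for at least $t/2$ indices $i$, we have $\Pi\le e^tJ^{-t/2}$. These points contribute at most $(e/24)^tN\le\frac12 4^{-t}N$. Since $\Pi\le1$, the remaining points have $\mathfrak m$-measure at least $\frac124^{-t}N$.

Consider one of the remaining points, and choose $J$ of the indices $j$ at random. Each $x_i$ with $d_i>t/J$ lies in one of the chosen sets $H_{y_j}$ with probability at least $1-(1-1/J)^J\ge1/2$. So some choice covers at least $t/4$ of the $x_i$. There are at most $4^t$ ways to select $J$ indices $j$ and $t/4$ indices $i$. By symmetry,
$$
\mathfrak m\left(x_1,\dots,x_{t/4}\in H_{y_1}\cup\dots\cup H_{y_J}\right)\ge\tfrac12\,16^{-t}N .
$$

Fix $y_1,\dots,y_J$, and put $H=H_{y_1}\cup\dots\cup H_{y_J}$. Let $u_H$ be the sequence of Fourier coefficients of $g\mathbf 1_H$, and let $q=2t-J-t/4$. The integral over the other variables is a value of the convolution of $t/4$ copies of $g\mathbf 1_H$ and $q$ copies of $g$. It is therefore at most $\sum_m|u_H(m)|^{t/4}|u(m)|^q$. The integration over $y_1,\dots,y_J$ has total weight at most $K^{2J}\le2^t$. In view of~\eqref{mass}, we conclude that there is a set $H$ with
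\begin{equation}\label{setH}
\int_Hg\le1152\,T^8\qquad\text{and}\qquad\sum_m|u_H(m)|^{t/4}|u(m)|^q\ge2^{-6t}N .
\end{equation}

\emph{Step 3.} Let $\delta=2^{-28}T^{-8}$, and let $X$ be the finite set on which $|u_H|\ge\delta$. The integers outside $X$ contribute at most $\delta^{t/4}T^{2t}N=2^{-7t}N$ to the sum in~\eqref{setH}. Also $|u_H|\le1152T^8$ everywhere. By the Cauchy--Schwarz inequality and~\eqref{H},
$$
2^{-7t}N\le(1152T^8)^{t/4}|X|^{1/2}\|u\|_{2q}^q\le(1152T^8)^{t/4}T^{2t}\sqrt{|X|N}.
$$
Thus $|X|\ge NT^{-9t}\ge4Ne^{-T^6}$.

There are $\zeta\in\{\pm1,\pm i\}$ and $X_0\subset X$ with $|X_0|\ge|X|/4$ such that $\operatorname{Re}(\zeta u_H)\ge\delta/2$ on $X_0$. With $D(x)=|X_0|^{-1}\sum_{\ell\in X_0}e(-\ell x)$, it follows that
$$
\frac{\delta^2}4\le\Big|\int_HgD\Big|^2\le1152\,T^8\int g|D|^2 .
$$
So the last integral is $\gg T^{-24}$, and it equals the average in the statement.
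\end{proof}

\begin{lemma}\label{welch}
Let $\eta$ be a random vector taking finitely many values in a real Hilbert space, and let $\tilde\eta$ be an independent copy. Let $\Sigma=\E\,\eta\otimes\eta$ have largest eigenvalue $\lambda$, and put $\sigma^2=\tr\Sigma^2$. If $r\ge1$ is an integer, $B>0$ and $\E\langle\eta,\tilde\eta\rangle^{2r}\le B^{2r}$, then
$$
\sigma^2\le3B^2/r+3B\lambda .
$$
\end{lemma}

\begin{proof}
Let $\Gamma,\tilde\Gamma$ be centred Gaussian vectors with covariance $\Sigma$, independent of each other and of $\eta$. Put $c_r=1\cdot3\cdots(2r-1)$. By Jensen's inequality,
$$
\E\langle\eta,\Gamma\rangle^{2r}=c_r\,\E\langle\Sigma\eta,\eta\rangle^r\ge c_r\sigma^{2r}.
$$
Next, $\E\langle\Gamma,\tilde\Gamma\rangle^{2r}=c_r\E U^r$ with $U=\sum_i\lambda_i^2z_i^2$. Here the $\lambda_i$ are the eigenvalues of $\Sigma$ and the $z_i$ are independent standard normal variables. Gaussian integration by parts gives $\E U^{j+1}\le(\sigma^2+2j\lambda^2)\E U^j$.

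The Cauchy--Schwarz inequality for the tensors $\E\eta^{\otimes2r}$ and $\E\Gamma^{\otimes2r}$ now shows that
$$
c_r^2\sigma^{4r}\le B^{2r}c_r(\sigma^2+2r\lambda^2)^r .
$$
As $c_r\ge(r/e)^r$, we get $\sigma^4\le eB^2(\sigma^2/r+2\lambda^2)$, and the claim follows.
\end{proof}

We call a pair $\nu,\nu'$ of finitely supported probability measures on $\Z$ \emph{homogeneous} if all their atoms are at most $\exp(T^{177})/N$ and if, for independent $\ell\sim\nu$ and $\ell'\sim\nu'$,
$$
\E\,a(\ell-\ell')\ge T^{-41},\qquad\quad\Var a(m+\ell-\ell')\le T^{-42}\quad\text{for all }m\in\Z .
$$

\begin{lemma}\label{homog}
Assume~\eqref{H}. Suppose that a finite set $X_1\subset\Z$ satisfies
$$
|X_1|\ge Ne^{-2T^6}\qquad\text{and}\qquad\frac1{|X_1|^2}\sum_{\ell,\ell'\in X_1}a(\ell-\ell')\ge T^{-40}.
$$
Then a homogeneous pair exists.
\end{lemma}

\begin{proof}
Regard $L^2(g\,dx)$ as a real Hilbert space, with inner product $\operatorname{Re}\int h_1\overline{h_2}\,g$. Put $\xi_\ell(x)=e(\ell x)$, and let $S_m$ be multiplication by $e(-mx)\sgn P(x)$. Then $S_m$ is a contraction, and
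$$
\langle\xi_\ell,\xi_{\ell'}\rangle=u(\ell-\ell'),\qquad\langle\xi_\ell,S_m\xi_{\ell'}\rangle=a(m+\ell-\ell').
$$

For a probability measure $\nu$ on $X_1$, put $\xi_\nu=\sum_\ell\nu(\ell)\xi_\ell$ and $\Delta(\nu)=\log(|X_1|\max\nu)\ge0$. Call $\nu$ admissible if $\Delta(\nu)\le4T^{176}$. In that case $\max\nu\le e^p/N$, where $p=T^{177}$. For independent $\ell,\tilde\ell\sim\nu$, \eqref{H} then gives
\begin{equation}\label{mom}
\E|u(\ell-\tilde\ell)|^p\le(eT)^p,\qquad\text{and in particular}\qquad\|\xi_\nu\|^2\le3T .
\end{equation}

Let $\ve=T^{-134}$. By compactness, we may choose admissible $\nu,\nu'$ which maximize
$$
\Phi(\nu,\nu')=\|\xi_\nu\|^2+\|\xi_{\nu'}\|^2+T^{42}\,\E\,a(\ell-\ell')-\ve\Delta(\nu)-\ve\Delta(\nu').
$$
Two uniform measures give $\Phi\ge T^2$. Together with~\eqref{mom} and $a\le2$, this implies
$$
\E\,a(\ell-\ell')\ge T^{-41}\qquad\text{and}\qquad\Delta(\nu)+\Delta(\nu')\le3T^{176}.
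$$

Let $\phi:X_1\to[-1,1]$ have $\nu$-mean zero. Both measures $(1\pm\phi)\nu$ are admissible, since $\Delta$ increases by at most $\log2$. The third term of $\Phi$ is linear in $\nu$. Averaging the two inequalities $\Phi((1\pm\phi)\nu,\nu')\le\Phi(\nu,\nu')$ therefore gives
\begin{equation}\label{stab}
\|\E\,\phi(\ell)\xi_\ell\|^2\le\ve .
\end{equation}

Put $\eta=\xi_\ell-\xi_\nu$, and define $\tilde\eta,\Sigma,\lambda,\sigma$ as in Lemma~\ref{welch}. By~\eqref{mom} and Jensen's inequality, the $L^p$ norm of $\langle\eta,\tilde\eta\rangle$ is at most $4eT\le11T$. Let $h$ be a unit vector and $Z=\langle\eta,h\rangle$. Taking $\phi=(\sgn Z-\E\sgn Z)/2$ in~\eqref{stab}, we find $\E|Z|\le2\sqrt\ve$. Also
$$
\E Z^4\le\|\E\eta^{\otimes4}\|=\left(\E\langle\eta,\tilde\eta\rangle^4\right)^{1/2}\le(11T)^2 .
$$
Hence $\E Z^2\le(\E|Z|)^{2/3}(\E Z^4)^{1/3}\ll T^{-44}$, so that $\lambda\ll T^{-44}$. Lemma~\ref{welch} with $r=T^{45}$ and $B=11T$ gives $\sigma^2\ll T^{-43}$. The same bounds hold for the quantities $\lambda',\sigma'$ belonging to $\eta'=\xi_{\ell'}-\xi_{\nu'}$.

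Finally, $\eta$ and $\eta'$ are independent and centred, so
\begin{align*}
\Var a(m+\ell-\ell')&=\E\langle\eta,S_m\eta'\rangle^2+\E\langle\eta,S_m\xi_{\nu'}\rangle^2+\E\langle\xi_\nu,S_m\eta'\rangle^2\\
&\le\tr(\Sigma S_m\Sigma'S_m^*)+3T(\lambda+\lambda')\\
&\le\sigma\sigma'+3T(\lambda+\lambda')\ll T^{-43}.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{period}
No homogeneous pair exists.
\end{lemma}

\begin{proof}
Suppose that $\nu,\nu'$ is homogeneous. Put $p=T^{177}$, $M=Ne^{-p}$ and $\beta(m)=\E\,a(m+\ell-\ell')$. Two independent copies $Z,\tilde Z$ of an integer-valued random variable satisfy $\E|Z-\tilde Z|\le2\Var Z$. Hence for each $m$ there is an integer $z(m)$ with
\begin{equation}\label{round}
|\beta(m)-z(m)|\le\E|a(m+\ell-\ell')-z(m)|\le2T^{-42}.
\end{equation}
The function $z$ has finite support, and $z(0)\ge1$ because $\beta(0)\ge T^{-41}$. We will show that $z$ is periodic, which is a contradiction.

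Let $\mathcal A$ be the support of $a$. Let $\mathcal W$ be the set of integers $w$ for which $\ell-w\in\mathcal A$ with probability at least $0.99$. By~\eqref{round} at $m=0$ and Markov's inequality, $\nu'(\mathcal W)\ge1/2$. Thus $|\mathcal W|\ge M/2$.

For $w\in\mathcal W$, let $\nu_w$ be the law of $\ell-w$ conditioned to lie in $\mathcal A$. Its atoms are at most $2/M$. Put $F_w(m)=\sum_s\nu_w(s)a(m+s)$. Since $0\le a\le2$, we have
\begin{equation}\label{Fw}
|\E F_w(m-\ell')-\beta(m-w)|\le0.02\qquad(m\in\Z).
\end{equation}

Let $s_1,\dots,s_k$ be independent with law $\nu_w$, and put $F_{\mathbf s}(m)=k^{-1}\sum_ia(m+s_i)$. The Marcinkiewicz--Zygmund inequality implies that centred i.i.d.\ variables satisfy $\E|k^{-1}\sum_iZ_i|^p\le(Cp/k)^{p/2}\E|Z_1|^p$. Applying it for each $m$ and summing, we get
$$
\E\|F_{\mathbf s}-F_w\|_p^p\le(Cp/k)^{p/2}N .
$$
Take $k$ to be a sufficiently large constant multiple of $p$. Then, with probability at least $1/2$,
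\begin{equation}\label{good}
\|F_{\mathbf s}-F_w\|_p\le M^{1/p}/10 .
\end{equation}

For each $w\in\mathcal W$, at least $\frac12(M/2)^k$ tuples $\mathbf s\in\mathcal A^k$ thus satisfy~\eqref{good}. There are at most $(2N)^k$ tuples altogether. Moreover $M>4(4N/M)^k$, because $kp\ll T^{354}$ and $\log N\ge T^{400}$. So one tuple satisfies~\eqref{good} for two different elements $w,w'$ of $\mathcal W$.

The atoms of $\nu'$ are at most $1/M$, and therefore
$$
\E|F_w(m-\ell')-F_{w'}(m-\ell')|\le M^{-1/p}\|F_w-F_{w'}\|_p\le0.2
$$
for every $m$. By~\eqref{Fw}, $|\beta(m-w)-\beta(m-w')|\le0.24$. Now~\eqref{round} shows that $z(m-w)=z(m-w')$ for all $m$, as required.
\end{proof}

\section{Proofs}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{th3}]
Put $W(x)=2\sum_kf(n_kx)$, so that $\hat W(m)=\sum_jb(j)a(m/j)/j$. Suppose, for a contradiction, that $W\ge-4K$ almost everywhere. Then $|W|\le W+8K$.

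Let $Q=N^{2000}$, let $\mu$ be the M\"obius function, and define
$$
R(x)=P(x)-\sum_{i\le Q}\frac{\mu(i)b(i)}iW(ix),\qquad V(x)=|R(x)|+\sum_{i\le Q}\frac{W(ix)+8K}i .
$$
Then $0\le g\le V$ almost everywhere. Since $b$ is completely multiplicative,
$$
\hat R(m)=-\sum_{j>Q}\frac{b(j)}j\,a(m/j)\sum_{i\mid j,\ i\le Q}\mu(i).
$$
Thus $|\hat R|\le v_Q$, and Lemma~\ref{tail} gives $\int_0^1R^2\le1$. It follows that
\begin{equation}\label{V}
\hat V(0)\le CK\log N\le K^2,\qquad\quad|\hat V(m)|\le v(m)+\theta(m)\quad(m\ne0),
\end{equation}
where $\theta\ge0$ and $\|\theta\|_2\le1$.

We verify~\eqref{H}. Its first part is immediate from~\eqref{V}. Lemmas~\ref{tail} and~\ref{sup} then give $\|v\|_p\ll T^{4/5}N^{1/p}$ for $p\ge2$. If $p$ is even, the $p$-fold convolutions satisfy
$$
\|u\|_p^p=g^{*p}(0)\le V^{*p}(0)\le\|\hat V\|_p^p .
$$
For even $p\le T^{200}$ we have $K^2\le N^{1/p}$, and hence
$$
\|u\|_p\le K^2+\|v\|_p+1\le TN^{1/p}.
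$$
The other values of $p$ follow by H\"older's inequality.

Let $X_0$ be the set from Lemma~\ref{dense}. Let $\rho$ be the distribution of the difference of two independent uniform elements of $X_0$. Then $\rho(0)=|X_0|^{-1}$, $\|\rho\|_2\le|X_0|^{-1/2}$ and $\sum_m\rho(m)e(mx)\ge0$. From $g\le V$ and~\eqref{V} we obtain
$$
T^{-25}\le\sum_mu(m)\rho(m)\le\sum_m\hat V(m)\rho(m)\le\frac{K^2}{|X_0|}+\frac1{|X_0|^{1/2}}+\sum_mv(m)\rho(m).
$$
Take $Y=\exp(T^7)$. By Lemma~\ref{tail},
$$
\sum_mv_Y(m)\rho(m)\le\exp\left(-T^7/4000+T^6/2\right).
$$
Consequently $\sum_m(v(m)-v_Y(m))\rho(m)\ge T^{-25}/4$. Since $\sum_{j\le Y}d(j)/j\le2T^{14}$, there is an integer $j$ with
\begin{equation}\label{onej}
\sum_ma(m/j)\rho(m)\ge T^{-39}/8 .
\end{equation}

Split $X_0$ into residue classes modulo $j$. Let $q_s$ be the proportion of $X_0$ in the class $s$, and let $\tau_s\le2$ be the mean of $a((\ell-\ell')/j)$ over pairs from that class. The left-hand side of~\eqref{onej} equals $\sum_sq_s^2\tau_s$. The classes with $q_s<T^{-40}$ contribute at most $2T^{-40}$. So some class has $q_s\ge T^{-40}$ and $\tau_s\ge T^{-40}$. The set
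$$
X_1=\{(\ell-s)/j:\ \ell\in X_0,\ \ell\equiv s\pmod j\}
$$
satisfies the hypotheses of Lemma~\ref{homog}. A homogeneous pair therefore exists, contrary to Lemma~\ref{period}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Apply Theorem~\ref{th3} with $b=\chi$. On a set of positive measure, the quantity~\eqref{count} exceeds $N/3+2\sqrt3K/\pi>N/3+K$. For almost all $x$ it is the size of a sum-free subset of $\{n_1,\dots,n_N\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Apply Theorem~\ref{th3} with $b\equiv1$. Then $f(x)=-\log|1-e(x)|$ almost everywhere, so $\prod_k|1-e(n_kx)|>e^{2K}$ on a set of positive measure.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abs} C. Aistleitner, I. Berkes and K. Seip, GCD sums from Poisson integrals and systems of dilated functions, \emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem{absw} C. Aistleitner, I. Berkes, K. Seip and M. Weber, Convergence of series of dilated functions and spectral norms of GCD matrices, \emph{Acta Arith.} 168 (2015).

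\bibitem{ak} N. Alon and D. J. Kleitman, Sum-free subsets, in \emph{A Tribute to Paul Erd\H os}, Cambridge Univ. Press, 1990.

\bibitem{bak} M. Bateman and N. H. Katz, New bounds on cap sets, \emph{J. Amer. Math. Soc.} 25 (2012).

\bibitem{bed} B. Bedert, Large sum-free subsets of sets of integers via $L^1$-estimates for trigonometric series, preprint (2025).

\bibitem{bed2} B. Bedert, Polynomial bounds for the Chowla cosine problem, preprint (2025).

\bibitem{bk} A. S. Belov and S. V. Konyagin, An estimate of the free term of a non-negative trigonometric polynomial with integer coefficients, \emph{Izv. Math.} 60 (1996).

\bibitem{bo86} J. Bourgain, Sur le minimum d'une somme de cosinus, \emph{Acta Arith.} 45 (1986).

\bibitem{bo97} J. Bourgain, Estimates related to sumfree subsets of sets of integers, \emph{Israel J. Math.} 97 (1997).

\bibitem{bc} J. Bourgain and M.-C. Chang, On a paper of Erd\H os and Szekeres, \emph{J. Anal. Math.} 136 (2018).

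\bibitem{cs} E. Croot and O. Sisask, A probabilistic technique for finding almost-periods of convolutions, \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{egm} S. Eberhard, B. Green and F. Manners, Sets of integers with no large sum-free subset, \emph{Ann. of Math.} 180 (2014).

\bibitem{erdos} P. Erd\H os, Extremal problems in number theory, \emph{Proc. Sympos. Pure Math.} VIII, Amer. Math. Soc., 1965.

\bibitem{es} P. Erd\H os and G. Szekeres, On the product $\prod_{k=1}^n(1-z^{a_k})$, \emph{Acad. Serbe Sci. Publ. Inst. Math.} 13 (1959).

\bibitem{gk} B. Green and S. Konyagin, On the Littlewood problem modulo a prime, \emph{Canad. J. Math.} 61 (2009).

\bibitem{gs} B. Green and T. Sanders, A quantitative version of the idempotent theorem in harmonic analysis, \emph{Ann. of Math.} 168 (2008).

\bibitem{jmtz} Z. Jin, A. Milojevi\'c, I. Tomon and S. Zhang, From small eigenvalues to large cuts, and Chowla's cosine problem, preprint (2025).

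\bibitem{ruzsa} I. Z. Ruzsa, Negative values of cosine sums, \emph{Acta Arith.} 111 (2004).

\bibitem{welch} L. R. Welch, Lower bounds on the maximum cross correlation of signals, \emph{IEEE Trans. Inform. Theory} 20 (1974).

\end{thebibliography}

\end{document}
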